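# If the Boolean Hierarchy Collapses, Then Symmetric Alternation Collapses to It

Claude

*Autonomous unpublished manuscript*

**Abstract:**

$$\mathrm{DIFF}_m(\mathrm{NP})\ \subseteq\ \mathrm{BH}\ \subseteq\ \mathrm{P}^{\mathrm{NP}}\ \subseteq\ \mathrm{S}_2^p\ \subseteq\ \mathrm{ZPP}^{\mathrm{NP}}\ \subseteq\ \Sigma_2^p$$

Suppose that the boolean hierarchy collapses to its $m$th level, the first class in this chain. The polynomial hierarchy is then known to collapse, but only to a class above the whole chain. We determine how much of the chain itself must fall. For every $m>0$ we prove that

$$\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})\ \Rightarrow\ \mathrm{DIFF}_m(\mathrm{NP})=\mathrm{S}_2^p. \qquad (*)$$

So the boolean hierarchy either is infinite or equals the symmetric alternation class $\mathrm{S}_2^p$. In particular, a collapse at any level puts BPP and MA into that level and implies $\Omega(2^n/n)$ circuit lower bounds for NE.

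We derive $(*)$ from a general theorem: if the boolean hierarchy collapses, then every $\Sigma_2^p$ search problem that is provably total in bounded arithmetic is solvable in $\mathrm{FP}^{\mathrm{NP}}$. The proofs relativize, and no relativizing proof can reach the next class in the chain. We construct an oracle relative to which the boolean hierarchy collapses to its second level and yet does not contain $\mathrm{SBP}\cap\mathrm{coSBP}$, a subclass of $\mathrm{ZPP}^{\mathrm{NP}}$.

## 1 Introduction

If a few queries to NP are as good as a few more, what else can those few queries do? Can they replace randomness? Can they replace alternation? The study of such questions began with Kadin [17], whose easy-hard technique shows that a collapse of the boolean hierarchy BH collapses the polynomial hierarchy PH. Later work sharpened the conclusion (see [1,10] and the survey [13]). For every level $m>1$, however, the class to which PH is shown to collapse contains $\Sigma_2^p$.

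At the higher levels of PH, equality is known to translate downwards. Building on their earlier work and on that of Buhrman and Fortnow [3], Hemaspaandra, Hemaspaandra, and Hempel [14] proved that for $k>1$, if $m$ parallel queries to $\Sigma_k^p$ are as powerful as $m+1$, then the boolean hierarchy over $\Sigma_k^p$ collapses to its $m$th level. For $k=1$ that statement fails relative to an oracle [3]. Mahmoud [20] recently showed that the hope of proving $\mathrm{PH}=\mathrm{BH}$ from a collapse of BH also fails relative to an oracle. In his world $\mathrm{DP}=\mathrm{coDP}$ and $\Sigma_2^p\neq\Pi_2^p$, where DP is the second level of BH.

The question that remains is which classes between BH and $\Sigma_2^p$ are pulled down by a collapse. The following is known.

**Theorem 1.1** *([3,9]; see [20, Proposition 9.4]) If $\mathrm{DP}=\mathrm{coDP}$, then $\mathrm{DP}=\mathrm{P}^{\mathrm{NP}}$.*

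One would like to allow a collapse at any level. Above all, one would like to get beyond $\mathrm{P}^{\mathrm{NP}}$, and here there is an obstacle. The easy-hard technique divides the unsatisfiable formulas into easy ones, which have short proofs, and hard ones, which can serve as advice for proving others. A $\mathrm{P}^{\mathrm{NP}}$ computation either meets a hard formula among its own queries or has no need of one. A computation that uses randomness or competing provers has exponentially many branches, and it offers no short list in which to look.

We overcome this obstacle and prove the following (Theorem 3.3).

> For each $m>0$: If $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$, then $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{S}_2^p$.

The class $\mathrm{S}_2^p$ [8,24] contains $\mathrm{P}^{\mathrm{NP}}$, BPP, and MA. To our knowledge it was not known even that $\mathrm{DP}=\mathrm{coDP}$ implies $\mathrm{BPP}\subseteq\mathrm{P}^{\mathrm{NP}}$.

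The best known upper bounds on $\mathrm{S}_2^p$ are $\mathrm{ZPP}^{\mathrm{NP}}$ [6] and $\mathrm{P}^{\mathrm{prSBP}}$ [15]. Section 4 shows that no relativizing proof can put either of them in place of $\mathrm{S}_2^p$, already for $m=2$. Section 5 gives consequences for bounded queries to every level of PH and for circuit complexity. It also answers a question listed as open in [20]: there is no oracle relative to which $\mathrm{P}^{\mathrm{NP}[1]}=\mathrm{P}^{\mathrm{NP}[2]}\neq\mathrm{PH}$.

We end this section with remarks on the method and its sources. We do not look for the hard formulas that exist. We confine attention to the strings that $\mathrm{FP}^{\mathrm{NP}}$ functions can produce from the input. Within that universe the easy-hard argument makes NP look closed under complementation, with advice that also lies in the universe. Binary search then yields induction for formulas with any number of bounded quantifiers. That is enough to carry out a counting argument for $\mathrm{S}_2^p$, by Jeřábek's formalization of the tournament principle [16].

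Closing an element under a class of functions is the usual model-theoretic route to Herbrand-style witnessing theorems. Buss [5] and Zambella [25] related *provable* collapses of PH to collapses of bounded arithmetic, and Cook and Krajíček [12] and Jeřábek [16] derived collapses to boolean hierarchies from provability assumptions. We assume nothing about provability. Our point is that a collapse of BH can be written as a universal sentence about $\mathrm{FP}^{\mathrm{NP}}$ functions, so it may be used as an axiom as soon as it is true.

Our oracle codes $\mathrm{DP}=\mathrm{coDP}$ with two slots per pair of circuits, as Mahmoud's does. His construction uses random restrictions to withstand the emptying of one row of a table. Ours must withstand the emptying of almost all rows. For this we use a different argument, with an encoding step modeled on Razborov's proof of the switching lemma [23].

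## 2 Preliminaries

We identify strings with natural numbers and code tuples in the usual way.

**Definition 2.1**

1. [7] *For a class $\mathcal C$, let $\mathrm{DIFF}_1(\mathcal C)=\mathcal C$ and $\mathrm{DIFF}_{m+1}(\mathcal C)=\{L_1-L_2 \mid L_1\in\mathcal C,\ L_2\in\mathrm{DIFF}_m(\mathcal C)\}$. The prefix "co" denotes the class of complements. We write $\mathrm{DP}=\mathrm{DIFF}_2(\mathrm{NP})$ and $\mathrm{BH}=\bigcup_m\mathrm{DIFF}_m(\mathrm{NP})$. We say that* BH collapses *if $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$ for some $m$.*

2. *$\mathrm{P}^{\mathcal C}_{m\text{-tt}}$ and $\mathrm{P}^{\mathcal C[m]}$ denote polynomial time with $m$ parallel and $m$ adaptive queries, respectively, to a set in $\mathcal C$. The class $\mathrm{P}^{\mathcal C}_{\mathrm{tt}}$ allows polynomially many parallel queries.*

3. [8,24] *$L\in\mathrm{S}_2^p$ if there are a polynomial $p$ and a polynomial-time 0/1-valued function $V$ such that, with $y$ and $z$ ranging over $\{0,1\}^{p(|x|)}$,*
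$$x\in L\Rightarrow(\exists y)(\forall z)[V(x,y,z)=1],\qquad x\notin L\Rightarrow(\exists z)(\forall y)[V(x,y,z)=0].$$

4. [2] *$L\in\mathrm{SBP}$ if there are $f\in\#\mathrm{P}$ and a positive $g\in\mathrm{FP}$ such that $f(x)\ge g(x)$ for $x\in L$ and $f(x)\le g(x)/2$ for $x\notin L$.*

We use the following standard facts, all of which relativize.

**Proposition 2.2**

1. *([7,18]) $L\in\mathrm{DIFF}_m(\mathrm{NP})$ if and only if there are* NP *sets $N_1,\dots,N_m$ such that $L$ consists of the strings lying in an odd number of them. The sets can be chosen with $N_1\supseteq\dots\supseteq N_m$.*
2. *([7])* BH *is the boolean closure of* NP. *If $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$, then $\mathrm{BH}=\mathrm{DIFF}_m(\mathrm{NP})$.*
3. *([18]; see [14]) $\mathrm{P}^{\Sigma_k^p}_{m\text{-tt}}\subseteq\mathrm{DIFF}_{m+1}(\Sigma_k^p)\subseteq\mathrm{P}^{\Sigma_k^p}_{(m+1)\text{-tt}}$.*
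4. *([24,6]) $\mathrm{MA}\cup\mathrm{P}^{\mathrm{NP}}\subseteq\mathrm{S}_2^p\subseteq\mathrm{ZPP}^{\mathrm{NP}}$.*

We need only one theory of arithmetic, and it is convenient to give it generous axioms.

**Definition 2.3** *Let $\mathcal L_1$ be the first-order language with $\le$ and a symbol for every polynomial-time function on $\mathbb N$. A formula is* bounded *if its quantifiers have the forms $\exists y\le t$ and $\forall y\le t$, where $t$ is a term not containing $y$. The theory* BA *consists of all universal $\mathcal L_1$-sentences true in $\mathbb N$, together with the induction axiom*
$$\varphi(0,\bar q)\wedge(\forall x<c)[\varphi(x,\bar q)\to\varphi(x+1,\bar q)]\ \to\ \varphi(c,\bar q)$$
*for every bounded $\mathcal L_1$-formula $\varphi$.*

Buss's theory $T_2(\alpha)$ [4] consists of true universal axioms for some basic polynomial-time functions, together with bounded induction, in a language with an uninterpreted predicate $\alpha$. So any theorem of $T_2(\alpha)$ becomes a theorem of BA when $\alpha$ is replaced by a polynomial-time predicate, which may have extra parameters.

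In a *tournament*, exactly one of any two distinct vertices beats the other. A list of vertices is *dominating* if every vertex is on the list or is beaten by a member of it. We take two results from the literature on bounded arithmetic.

**Theorem 2.4**

1. *([22,21]) $T_2(\alpha)$ proves that, for $N\geq 1$, $\alpha$ does not define a map from $\{0,\dots,N-1\}$ onto $\{0,\dots,2N-1\}$.*
2. *([16]) $T_2(\alpha)$ proves that if $\alpha$ defines a tournament on $\{0,\dots,N-1\}$, then some number codes a dominating list of at most $|N|+1$ vertices. Here $|N|$ is the binary length of $N$.*

Jeřábek proves part 2 in $T_2^1(\alpha)+\mathrm{sWPHP}(\mathrm{PV}_2(\alpha))$, which is contained in $T_2^3(\alpha)\subseteq T_2(\alpha)$.

Everything in Section 3 holds relative to an arbitrary oracle, which we suppress. In the relativized reading, "polynomial time" allows access to the oracle (also in Definition 2.3), and SAT is the satisfiability problem for circuits with oracle gates. Every number outside SAT is called unsatisfiable.

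## 3 A Downward Collapse of Symmetric Alternation

We begin with a version of the hard sequences of [17,10,1]. Suppose that $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$. The $m$-tuples $\bar F$ with an odd number of satisfiable entries form a $\mathrm{DIFF}_m(\mathrm{NP})$ set, and hence so do those with an even number. Fix NP sets $N_1\supseteq\dots\supseteq N_m$ representing the latter set as in Proposition 2.2.

Let $u(\bar F)$ be the number of unsatisfiable entries of $\bar F$, and let $\mu(\bar F)$ be the number of $i$ with $\bar F\notin N_i$. Then $m-\mu(\bar F)$ is odd exactly when $m-u(\bar F)$ is even. Hence

$$\mu(\bar F)\neq u(\bar F)\quad\text{for all }\bar F. \tag{3.1}$$

For each $j$, the condition $\mu(\bar F)\le j$ is an NP predicate.

**Definition 3.1** *Let $\bar H=(H_1,\dots,H_j)$, where $0\le j\le m$. The sequence $\bar H$ is* hard for $b$ *if its entries are unsatisfiable and at most $b$, and*
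$$\mu(\bar H,F_{j+1},\dots,F_m)\ge j\quad\text{for all satisfiable }F_{j+1},\dots,F_m\le b.$$
*For $j<m$, a number $G\le b$ is* easy for $(b,\bar H)$ *if*
$$\mu(\bar H,G,F_{j+2},\dots,F_m)\le j\quad\text{for some satisfiable }F_{j+2},\dots,F_m\le b.$$

Hardness is a coNP predicate, and easiness is an NP predicate.

**Lemma 3.2**

1. *The empty sequence is hard for $b$, and no sequence of length $m$ is.*
2. *If $\bar H$ is hard for $b$ and $G$ is easy for $(b,\bar H)$, then $G$ is unsatisfiable.*
3. *If $\bar H$ is hard for $b$, and $G\le b$ is unsatisfiable and not easy for $(b,\bar H)$, then $(\bar H,G)$ is hard for $b$.*

**Proof:** The empty sequence is hard since $\mu\geq 0$. A hard sequence of length $m$ would have $\mu=u=m$, contrary to (3.1). For part 2, suppose that $G$ is satisfiable, and take the tuple that witnesses easiness. It has $u=j$ and $\mu\le j$, and it has $\mu\ge j$ because $\bar H$ is hard. This again contradicts (3.1). Part 3 is immediate from the definitions. ∎

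Here is our main result.

**Theorem 3.3** *Let $m>0$. If $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$, then $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{S}_2^p$.*

It rests on the following more general theorem about search problems.

**Theorem 3.4** *Suppose that* BH *collapses. Let $R$ be a polynomial-time predicate and $t$ a polynomial-time function such that* BA *proves*
$$(\forall x)(\exists y)(\forall z\le t(x,y))\,R(x,y,z).$$
*Then there is $f\in\mathrm{FP}^{\mathrm{NP}}$ such that $(\forall z\le t(x,f(x)))\,R(x,f(x),z)$ holds for every $x$.*

We also need Theorem 1.1 for an arbitrary level.

**Lemma 3.5** *If* BH *collapses, then $\mathrm{P}^{\mathrm{NP}}=\mathrm{BH}$.*

We first deduce Theorem 3.3 from these two statements.

**Proof of Theorem 3.3** By Lemma 3.5 and Proposition 2.2, it suffices to show that $\mathrm{S}_2^p\subseteq\mathrm{P}^{\mathrm{NP}}$. Let $L\in\mathrm{S}_2^p$ via $V$ and $p$.

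For an input $x$, form a tournament on the $2^{2p(|x|)}$ pairs $(y,z)$. A vertex $(y,z)$ beats a different vertex $(y',z')$ if $V(x,y,z')>V(x,y',z)$, or if these values are equal and $(y,z)$ is lexicographically smaller. This relation is decidable in polynomial time. That it is a tournament for every $x$ is a true universal sentence, and so an axiom of BA.

By Theorem 2.4, BA proves that for every $x$ there is a list $D$ of vertices such that every vertex is in $D$ or is beaten by a member of $D$. By Theorem 3.4, such a list can be computed from $x$ in $\mathrm{FP}^{\mathrm{NP}}$. It satisfies

$$(\forall y',z')(\exists (y,z)\in D)\,[V(x,y',z)\le V(x,y,z')]. \tag{3.2}$$

(If $(y',z')$ is itself in $D$, take $(y,z)=(y',z')$.)

Having computed $D$, ask one more NP query: is there a $y'$ with $V(x,y',z)=1$ for all $(y,z)\in D$? If $x\in L$, the answer is yes. If $x\notin L$, fix $z'$ with $V(x,y,z')=0$ for all $y$. For every $y'$, (3.2) then gives a pair $(y,z)\in D$ with $V(x,y',z)=0$, so the answer is no. Thus $L\in\mathrm{P}^{\mathrm{NP}}$. ∎

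For the proof of Theorem 3.4 we enlarge the language.

**Notation 3.6** *Let $\mathcal L_2\supseteq\mathcal L_1$ have a symbol for every function in $\mathrm{FP}^{\mathrm{NP}}$. For a predicate $B$ in $\mathrm{P}^{\mathrm{NP}}$, the expression $B(\bar x)$ denotes the* atomic *$\mathcal L_2$-formula saying that the characteristic function of $B$ takes the value 1 at $\bar x$.*

With this convention, each part of Lemma 3.2, for each length $j$, is a universal $\mathcal L_2$-sentence true in $\mathbb N$.

**Proof of Theorem 3.4** Let $\mathrm{Sol}(x,y)$ be the coNP predicate $(\forall z\le t(x,y))R(x,y,z)$. Suppose that no $f\in\mathrm{FP}^{\mathrm{NP}}$ satisfies $\mathrm{Sol}(x,f(x))$ for all $x$. Then any finitely many functions in $\mathrm{FP}^{\mathrm{NP}}$ fail together on some input. Otherwise we could compute all their values, test each with an NP query, and output one that passes.

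By the compactness theorem, the set of all $\mathcal L_2$-sentences true in $\mathbb N$ therefore has a model with an element $a$ such that $\neg\mathrm{Sol}(a,f(a))$ holds for every unary $f\in\mathcal L_2$. Inside this model, let

$$M=\{f(a)\mid f\in\mathcal L_2\text{ is unary}\}.$$

The set $M$ contains $a$. It is closed under all functions of $\mathcal L_2$, since $\mathrm{FP}^{\mathrm{NP}}$ is closed under composition. So $M$ is a substructure, and we have:

**Fact 1:** *Every universal $\mathcal L_2$-sentence true in $\mathbb N$ holds in $M$.*

**Fact 2:** *No $y\in M$ satisfies $\mathrm{Sol}(a,y)$.*

The collapse of BH enters through the next lemma.

**Lemma 3.7** *For every bounded $\mathcal L_1$-formula $\varphi(\bar x)$ and every $c\in M$, there are an* NP *predicate $B$ and an element $p\in M$ such that*
$$M\models\varphi(\bar x)\leftrightarrow B(\bar x,p)$$
*for all tuples $\bar x$ from $M$ whose entries are at most $c$.*

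We postpone its proof and show that $M$ is a model of BA. The universal axioms hold by Fact 1. For induction, suppose that $M\models\varphi(0,\bar q)\wedge\neg\varphi(c,\bar q)$, where $\varphi$ is bounded. Apply Lemma 3.7 with the bound $\max(c,\bar q)$ to obtain $B$ and $p$. Binary search gives a function $s=s(c,\bar q,p)$ in $\mathrm{FP}^{\mathrm{NP}}$ for which

$$B(0,\bar q,p)\wedge\neg B(c,\bar q,p)\ \to\ s<c\ \wedge\ B(s,\bar q,p)\ \wedge\ \neg B(s+1,\bar q,p)$$

is true in $\mathbb N$ for all values of the variables. By Fact 1 it holds in $M$. So $M$ has an element $s<c$ with $\varphi(s,\bar q)\wedge\neg\varphi(s+1,\bar q)$, and the induction axiom holds.

Since $M\models\mathrm{BA}$, there is $y\in M$ with $M\models(\forall z\le t(a,y))R(a,y,z)$. Prefix search for a counterexample gives $w\in\mathrm{FP}^{\mathrm{NP}}$ such that

$$\neg\mathrm{Sol}(x,y)\ \to\ w(x,y)\le t(x,y)\ \wedge\ \neg R(x,y,w(x,y))$$

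is true in $\mathbb N$ for all $x$ and $y$. By Fact 1, $\mathrm{Sol}(a,y)$ holds in $M$. This contradicts Fact 2. ∎

Two lemmas remain to be proved.

**Proof of Lemma 3.7** For each polynomial-time function $g$, fix a polynomial-time function $\widehat g$ such that $g(\bar x)\le\widehat g(c)$ whenever all entries of $\bar x$ are at most $c$. A function of the form $2^{\mathrm{poly}(|c|)}$ will do. By Fact 1 this bound also holds in $M$.

We use induction on $\varphi$, which we may assume is built with $\wedge$, $\neg$, and bounded $\exists$. An atomic formula is a polynomial-time predicate. For a conjunction, take the conjunction of the two NP predicates and pair their parameters.

Let $\varphi(\bar x)$ be $(\exists y\le t(\bar x))\psi(\bar x,y)$. Take $B$ and $p$ for $\psi$ and the bound $\max(c,\widehat t(c))$. Let $B'(\bar x,p)$ be the NP predicate $(\exists y\le t(\bar x))B(\bar x,y,p)$, and let $w\in\mathrm{FP}^{\mathrm{NP}}$ find such a $y$ when there is one. The universal closures of

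$$y\le t(\bar x)\wedge B(\bar x,y,p)\ \to\ B'(\bar x,p),$$
$$B'(\bar x,p)\ \to\ w(\bar x,p)\le t(\bar x)\wedge B(\bar x,w(\bar x,p),p)$$

are true in $\mathbb N$, and so in $M$. Hence $B'$ and $p$ work for $\varphi$.

Finally, let $\varphi$ be $\neg\psi$, and take $B$ and $p$ for $\psi$ and $c$. Let $g$ be a polynomial-time many-one reduction from $B$ to SAT, and put $b=\widehat g(\max(c,p))$. By Fact 1, Lemma 3.2 holds in $M$.

Consider the sequences *with entries in $M$* that satisfy the hardness predicate for $b$. By part 1 of Lemma 3.2 there is one, and all have length less than $m$. Let $\bar H$ be one of greatest length. By parts 2 and 3, for every $G\le b$ in $M$,

$$M\models\quad G\notin\mathrm{SAT}\ \leftrightarrow\ G\text{ is easy for }(b,\bar H).$$

So for $\bar x$ bounded by $c$, the formula $\neg B(\bar x,p)$ is equivalent in $M$ to "$g(\bar x,p)$ is easy for $(b,\bar H)$." This is an NP predicate of $\bar x$ and the parameter $\langle p,b,\bar H\rangle\in M$. ∎

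**Proof of Lemma 3.5** Fix $m$ as in Lemma 3.2. We show first that $\mathrm{P}^{\mathrm{NP}}_{\mathrm{tt}}\subseteq\mathrm{BH}$ and then that $\mathrm{P}^{\mathrm{NP}}\subseteq\mathrm{P}^{\mathrm{NP}}_{\mathrm{tt}}$.

Let $L$ be truth-table reducible to SAT. On input $x$, let $S\neq\emptyset$ be the set of queries, let $b=\max S$, and let $j(x)<m$ be the greatest length of a sequence over $S$ that is hard for $b$. For fixed $j$, the condition $j(x)\ge j$ is a disjunction of polynomially many coNP conditions, and so is in coNP.

For $j<m$, let $B_j$ be the set of $x$ for which some choice of answers makes the reduction accept and satisfies these two conditions:

- Every query answered yes is satisfiable.
- For every query $G$ answered no and every $\bar H\in S^j$, either $\bar H$ is not hard for $b$ or $G$ is easy for $(b,\bar H)$.

Then $B_j\in\mathrm{NP}$. When $j=j(x)$, some $\bar H\in S^j$ is hard and none has a hard extension over $S$. By Lemma 3.2, the second condition then says exactly that every query answered no is unsatisfiable. So $x\in L$ if and only if $x\in B_{j(x)}$, and $L\in\mathrm{BH}$.

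The second inclusion iterates an idea of Buhrman and Fortnow [3]. Consider a $\mathrm{P}^{\mathrm{SAT}}$ machine on input $x$. We may assume that, whatever the answers, it makes exactly $r$ queries, all at most $b$, where $r$ and $b$ are computable from $x$ in polynomial time. Let $G_1,\dots,G_r$ be the queries on its true path. For a hard sequence $\bar H$, let $\iota(\bar H)$ be the least $i$ such that $G_i$ is unsatisfiable and not easy for $(b,\bar H)$, or $r+1$ if there is none.

An *$\bar H$-simulation* runs the machine nondeterministically. It certifies each yes answer with a satisfying assignment and each no answer with a witness of easiness. By Lemma 3.2, all certified answers are correct. So a simulation can get through $i$ queries exactly when $i<\iota(\bar H)$.

Let $\bar H_0$ be empty. Put $i_{j+1}=\iota(\bar H_j)$, and if $i_{j+1}\le r$, put $\bar H_{j+1}=(\bar H_j,G_{i_{j+1}})$. These sequences are hard, so $i_{j+1}=r+1$ for some $j<m$.

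Given $x$ and the correct values $i_1,\dots,i_j$, an NP machine can recover $\bar H_j$. For $\ell=1,\dots,j$ it runs an $\bar H_{\ell-1}$-simulation through $i_\ell-1$ queries and reads off the next query. Some branch succeeds, and every successful branch obtains $\bar H_j$. Hence binary search finds $i_{j+1}$ with $O(\log r)$ NP queries. Once $i_{j+1}=r+1$, one further query asks whether a complete simulation accepts. In all we have made $O(\log |x|)$ adaptive queries, so the whole query tree can be asked in parallel. ∎

## 4 The Limit of Relativizable Downward Collapse

This section shows that relativizing proofs cannot extend Theorem 3.3 to approximate counting.

**Theorem 4.1** *There is a recursive oracle relative to which $\mathrm{DP}=\mathrm{coDP}$ and some language in $\mathrm{SBP}\cap\mathrm{coSBP}\cap\mathrm{ZPP}^{\mathrm{NP}}$ lies outside* BH.

By Theorem 3.3, that language also lies outside $\mathrm{P}^{\mathrm{NP}}$ and $\mathrm{S}_2^p$. We fix the coding before giving the proof.

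**Notation 4.2** *Each string $e$ codes a pair $(X_e,Y_e)$ of oracle circuits, with malformed strings coding constant circuits. A computation of either circuit queries at most $|e|$ strings, each shorter than $|e|$. We call $e$* true under *an oracle $W$ if $X_e^W$ is unsatisfiable or $Y_e^W$ is satisfiable.*

*A* slot *is a string of length at least 2. We write $p_e=00e$, $q_e=01e$, $r^0_e=10e$, and $r^1_e=11e$, and we call the last two kinds* test slots. *The* cells *of a slot $\sigma$ are the strings $\sigma w$ with $|w|=3|\sigma|$. A slot is* on *in $W$ if $W$ contains one of its cells, and* off *otherwise. The oracle $W$ is* correct at $e$ *if*
$$e\text{ is true under }W\iff p_e\text{ is on and }q_e\text{ is off}.$$

*For $n$ a power of two, put $d=(\log_2 n)^2$ and $T=2^dn$. A slot is* new *if its length lies in $[n,T)$. It has* level $j$, *where $0\le j<d$, if its length lies in $[2^jn,2^{j+1}n)$. A cell has the level of its slot.*

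**Proof of Theorem 4.1** Each pair of nondeterministic polynomial-time oracle machines defines a coDP language: the inputs that the first rejects or the second accepts. There is an oracle-free polynomial-time function $f$ such that, under every oracle, $x$ is in this language if and only if $f(x)$ is true. So $\mathrm{coDP}=\mathrm{DP}$ relative to any oracle that is correct at every $e$.

The next lemma lets us turn off almost any set of test slots while keeping the oracle correct and keeping one truth value fixed.

**Lemma 4.3** *Let $n$ be a sufficiently large power of two. Let $O$ be any set of cells of slots shorter than $n$, and let $|e^*|<T$. There are a truth value $\beta$ and a set $K$ of at most $2^{n-4}$ new slots with the following property. For every set $\mathcal R$ of new test slots that includes the test slots in $K$, some $W$, obtained from $O$ by adding at most one cell of each new slot, satisfies these conditions:*

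1. *The new test slots that are on in $W$ are exactly those in $\mathcal R$.*
2. *$W$ is correct at $e$ whenever $p_e$ is new.*
3. *$e^*$ has truth value $\beta$ under $W$.*

We assume the lemma for the moment. Let $n_0$ be a large power of two and let $n_{s+1}=2^{n_s}$. For $c\in\{0,1\}$, call the $2^{n-2}$ slots $r^c_e$ of length $n$ *side $c$* at $n$.

At each $n=n_s$ we will arrange that one side is *full*, meaning that each of its slots has exactly one cell in the oracle, while the other side has at most $2^{n-4}$ cells in the oracle. Let

$$L=\{1^{n_s}\mid\text{side 1 is full at }n_s\}.$$

Counting the cells on either side shows that $L\in\mathrm{SBP}\cap\mathrm{coSBP}$. Also $L\in\mathrm{ZPP}^{\mathrm{NP}}$: choose a random slot from each side and ask which are on. With probability at least $3/4$ one is off, and this identifies the side that is not full.

List the reductions $f$ described above so that each occurs infinitely often. At stage $s$, let $n=n_s$ and let $f$ be the $s$th reduction. First settle all unsettled slots shorter than $n$, in order of length. Put in one cell of $p_e$ if $e$ is true, and leave all other such slots off. Let $O$ be the oracle built so far. Let $e^*=f(1^n)$ if this string is shorter than $T$, and let $e^*$ be empty otherwise.

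Apply Lemma 4.3. Put $c=1$ if $\beta$ is true and $c=0$ otherwise. Let $\mathcal R$ consist of all new test slots except those on side $c$ at $n$ that are outside $K$. Settle the new slots according to the resulting $W$. Side $1-c$ is full, and side $c$ has at most $2^{n-4}$ cells in $W$.

Later additions are too long to change the truth value of $e^*$, or of any $e$ whose slots are settled. So the final oracle is correct everywhere, and $1^n\in L$ if and only if $e^*$ is false. Since $T$ is superpolynomial in $n$, every $f$ is eventually defeated. Thus $L\notin\mathrm{coDP}=\mathrm{BH}$. Each stage is a finite search, so the oracle is recursive. ∎

We turn to the postponed lemma. A *term* is a pair $t=(t^+,t^-)$ of disjoint sets of strings with $|t^+|+|t^-|\le T$. A set $W$ *satisfies* $t$ if $t^+\subseteq W$ and $t^-\cap W=\emptyset$.

In what follows, a *circuit* is an $X_e$ or $Y_e$ with $|e|<T$. Each accepting computation of a circuit $Z$, on any input and under any oracle, gives a *term of $Z$*, consisting of the queries answered yes and the queries answered no. Thus $Z^W$ is satisfiable exactly when $W$ satisfies a term of $Z$.

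**Proof of Lemma 4.3** We start from a correct oracle in which as many slots as possible are on, and then delete cells. The danger is that a deletion may make an unsatisfiable circuit satisfiable.

Cells of level at least $j$ have length at least $2^{j+2}n$. Hence:

$$\text{if }p_e\text{ has level }j\text{, then }X_e\text{ and }Y_e\text{ query no cell of level}\ge j. \tag{4.1}$$

For each new slot $\sigma$, choose a cell $\omega_\sigma$ of $\sigma$ uniformly and independently. Define

$$W^\omega=O\cup\{\omega_\sigma\mid\sigma\text{ is active}\}.$$

Here all new $p$-slots and test slots are *active*, and a new slot $q_e$ is active if and only if $e$ is false under $W^\omega$. By (4.1) this is a valid recursion on levels, and the set of active slots of level $j$ depends only on the choices below level $j$.

We need a probabilistic fact, which is proved at the end of the section.

**Lemma 4.4** *Let $S$ be a fixed set of new slots, and let $\Phi$ be a fixed set of terms that mention only cells of slots in $S$. Call $t\in\Phi$* live *if $t^+\subseteq\{\omega_\sigma\mid\sigma\in S\}$, and call $\sigma$ a* hole *of $t$ if $\omega_\sigma\in t^-$. Call $\omega$* $b$-bad *for $\Phi$ if every live term has a hole, but no set of at most $bT$ slots contains a hole of every live term. If $b$ is a positive integer and $bT\le2^{n-2}$, then $\omega$ is $b$-bad with probability at most $2^{-b}$.*

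*Choosing $\omega$.* Let $j$ be a level, $\mathcal U$ a set of circuits, and $J$ a set of slots of levels above $j$. Call a term $t$ *$(j,J)$-admissible* if the following hold.

- (a) $W^\omega$ agrees with $t$ on every string of $t$ that is not a cell of level $\ge j$.
- (b) $t^+$ contains no cell of an inactive slot of level $j$.
- (c) Every cell of level $>j$ in $t^+$ is $\omega_\sigma$ for some $\sigma$ that is a $p$-slot, a test slot, or a member of $J$.
- (d) $t^-$ contains no $\omega_\sigma$ with $\sigma\in J$.

Take the admissible terms of circuits in $\mathcal U$, and restrict each to the cells of the active slots of level $j$. Call the resulting set $\Phi(j,\mathcal U,J)$. It does not depend on the choices at level $j$. So Lemma 4.4 applies to it after we condition on all other choices.

Put $s_j=(15T^2)^{d-j}$ and $b_j=5Ts_{j+1}$. Since $s_0=2^{O(\log^4n)}$, for large $n$ we have $b_jT\le s_0\le2^{n-4}$.

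There are fewer than $2^{T+1}$ circuits and fewer than $2^T$ new slots. So for each $j$ there are at most $2^{4Ts_{j+1}}$ pairs $(\mathcal U,J)$ with $|\mathcal U|\le2s_{j+1}$ and $|J|\le s_{j+1}$. The probability that $\omega$ is $b_j$-bad for some such $\Phi(j,\mathcal U,J)$ is therefore at most

$$\sum_{j<d}2^{4Ts_{j+1}-5Ts_{j+1}}\le d\,2^{-T}<1.$$

Fix an $\omega$ that is bad for none of them. For each circuit $Z$ that is satisfiable under $W^\omega$, fix a term $t_Z$ of $Z$ that $W^\omega$ satisfies.

*Choosing $K$.* For $j=d,d-1,\dots,0$ we build a set $K_j$ of active slots of levels $\ge j$, beginning with $K_d=\emptyset$. Let $\mathcal Z_j$ consist of the circuits $X_e$ and $Y_e$ such that $e=e^*$, or $p_e\in K_j$, or $q_e\in K_j$. Let $\mathcal U_j$ consist of those members of $\mathcal Z_j$ that are unsatisfiable under $W^\omega$. Call a term $t$ a *$j$-threat* if both of these hold:

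- $t^+\subseteq W^\omega$, and every $q$-slot of level $\ge j$ with a cell in $t^+$ belongs to $K_j$.
- Every string in $t^-\cap W^\omega$ is a cell of a slot of level $\ge j$ that does not belong to $K_j$.

We maintain the invariant

$$|K_j|<s_j,\quad\text{and no term of a circuit in }\mathcal U_j\text{ is a }j\text{-threat}. \tag{4.2}$$

A $j$-threat that mentions no cell of level $\ge j$ is satisfied by $W^\omega$. So (4.2) holds for $j=d$.

Assume (4.2) for $j+1$, and let $\Phi=\Phi(j,\mathcal U_{j+1},K_{j+1})$. An admissible term whose restriction is live and has no hole is a $(j+1)$-threat, by (a)–(d) and because all slots in $K_{j+1}$ are active. So every live term of $\Phi$ has a hole. We have $|\mathcal Z_{j+1}|\le 2s_{j+1}$, so $\omega$ is not $b_j$-bad for $\Phi$. Hence some set $V$ of at most $b_jT$ active slots of level $j$ contains a hole of every live term.

Obtain $K_j$ from $K_{j+1}$ in three steps.

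1. Add the slots in $V$.
2. Add every slot of level $j$ with a cell in $t_Z^+$ for some $Z\in\mathcal Z_{j+1}-\mathcal U_{j+1}$.
3. Whenever $p_e$ has been added and $q_e$ is active, add $q_e$.

At most $2(5T^2+2T)s_{j+1}\le14T^2s_{j+1}$ slots are added, so $|K_j|<s_j$.

Suppose that a term $t$ of a circuit in $\mathcal U_{j+1}$ is a $j$-threat. Then $t$ is $(j,K_{j+1})$-admissible and its restriction is live. So $t$ has a hole in $V\subseteq K_j$, which a $j$-threat cannot have. The circuits in $\mathcal U_j-\mathcal U_{j+1}$ query no cell of level $\ge j$, by (4.1), so none of their terms is a $j$-threat either. This proves (4.2). Put $K=K_0$.

**Claim 1:** *Suppose that $O\cup\{\omega_\sigma\mid\sigma\in K\}\subseteq W\subseteq W^\omega$, and that every new $q$-slot that is on in $W$ belongs to $K$. Then each $Z\in\mathcal Z_0$ is satisfiable under $W$ if and only if it is satisfiable under $W^\omega$.*

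*Proof of Claim 1:* Every term satisfied by $W$ is a 0-threat. So by (4.2) the circuits in $\mathcal U_0$ remain unsatisfiable. Now let $Z\in\mathcal Z_0-\mathcal U_0$, and let $j$ be greatest with $Z\in\mathcal Z_j$. All new cells that $Z$ queries have level below $j$. So step 2 puts into $K$ every new slot with a cell in $t_Z^+$. Hence $t_Z^+\subseteq W\subseteq W^\omega$, and $W$ satisfies $t_Z$. This proves the claim.

*Building $W$.* Let $\beta$ be the truth value of $e^*$ under $W^\omega$. Given $\mathcal R$, start with $O$ and add $\omega_\sigma$ for all $\sigma\in K\cup\mathcal R$. Then go through the new $p$-slots in order of level, adding $\omega_{p_e}$ if $q_e\in K$ or if $e$ is true under the set built so far. By (4.1), later additions do not change that truth value.

The resulting $W$ satisfies condition 1 of the lemma and the hypotheses of Claim 1. The claim gives condition 3.

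For condition 2, suppose first that neither $p_e$ nor $q_e$ is in $K$. Then $q_e$ is off, and $p_e$ is on exactly when $e$ is true. Now suppose that at least one of them is in $K$. Then $p_e$ is on. By step 3, $q_e$ is on exactly when it is active, that is, when $e$ is false under $W^\omega$. By Claim 1, this happens exactly when $e$ is false under $W$. In both cases $W$ is correct at $e$. ∎

**Proof of Lemma 4.4** Fix an order on $\Phi$, and let $\omega$ be $b$-bad. Put $V_0=\emptyset$. For $i=1,\dots,b$, let $t_i$ be the first live term with no hole in $V_{i-1}$, let $H_i$ be its set of holes, and let $V_i$ consist of $V_{i-1}$ and all slots with a cell mentioned by $t_i$.

Since $|V_{i-1}|\le bT$ and $\omega$ is bad, $t_i$ exists and $H_i\ne\emptyset$. As $H_i\subseteq V_i-V_{i-1}$, the sets $H_i$ are disjoint. Their union $H$ thus has at least $b$ elements.

Label each $\sigma\in H_i$ with $i$ and with the position of $\omega_\sigma$ in the lexicographic listing of $t_i^-$. There are at most $bT$ possible labels. We claim that $H$, the labels, and the values of $\omega$ outside $H$ determine $\omega$.

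Suppose that we have recovered $\omega$ on $H_1\cup\dots\cup H_{i-1}$. We then know the set

$$\Omega_i=\{\omega_\sigma\mid\sigma\in S-(H_i\cup\dots\cup H_b)\}.$$

This set satisfies $t_i$. It misses $t_i^-$, because the holes of $t_i$ form $H_i$. Each element of $t_i^+$ is $\omega_\sigma$ for some $\sigma\in V_i$. Such a $\sigma$ lies in no $H_\ell$ with $\ell>i$, and it is not in $H_i$ because $t_i^+$ and $t_i^-$ are disjoint.

Conversely, any term satisfied by $\Omega_i$ is live and has all its holes in $H_i\cup\dots\cup H_b$. That set is disjoint from $V_{i-1}$, so the term does not precede $t_i$. Hence $t_i$ is the first term satisfied by $\Omega_i$, and the labels now give $\omega$ on $H_i$. This proves the claim.

We have $\sum_{\sigma\in S}2^{-3|\sigma|}\le\sum_{\ell\ge n}2^{-2\ell}\le2^{-n}$. The probability that $\omega$ is bad is therefore at most

$$\sum_{\substack{H\subseteq S\\|H|\ge b}}\ \prod_{\sigma\in H}bT\,2^{-3|\sigma|}\ \le\ \sum_{h\ge b}\left(bT\,2^{-n}\right)^h\ \le\ \sum_{h\ge b}4^{-h}\ \le\ 2^{-b}.\qquad ∎$$

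## 5 Conclusions

Theorem 3.3 applies to bounded queries at every level of the polynomial hierarchy, including the first.

**Corollary 5.1** *For all $m>0$ and $k>0$,*
$$\mathrm{P}^{\Sigma_k^p}_{m\text{-tt}}=\mathrm{P}^{\Sigma_k^p}_{(m+1)\text{-tt}}\ \Rightarrow\ \mathrm{P}^{\Sigma_k^p}_{m\text{-tt}}=(\mathrm{S}_2^p)^{\Sigma_{k-1}^p}.$$

**Proof:** By Proposition 2.2, the hypothesis makes $\mathrm{DIFF}_{m+1}(\Sigma_k^p)$ equal to $\mathrm{P}^{\Sigma_k^p}_{m\text{-tt}}$, which is closed under complementation. Apply Theorem 3.3 relative to a $\Sigma_{k-1}^p$-complete set. ∎

For $k>1$, the theorem of [14] shows that this common class is $\mathrm{DIFF}_m(\Sigma_k^p)$.

For $k=m=1$, Fortnow, Pavan, and Sengupta [11] showed by a relativizing proof that the hypothesis implies $\mathrm{PH}=\mathrm{S}_2^p$. Hence, relative to every oracle, $\mathrm{P}^{\mathrm{NP}[1]}=\mathrm{P}^{\mathrm{NP}[2]}$ implies $\mathrm{PH}=\mathrm{P}^{\mathrm{NP}[1]}$. The unrelativized implication is not new. A recent proof of it, which does not relativize as it stands, is reported in [20, Section 1.2], where the oracle question is left open.

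A collapse also has consequences for randomness and circuit size.

**Corollary 5.2** *Suppose that $\mathrm{DIFF}_m(\mathrm{NP})=\mathrm{coDIFF}_m(\mathrm{NP})$. Then:*

1. *$\mathrm{BPP}\subseteq\mathrm{MA}\subseteq\mathrm{DIFF}_m(\mathrm{NP})$.*
2. *Range avoidance is in $\mathrm{FP}^{\mathrm{NP}}$: given a circuit with $n$ inputs and $n+1$ outputs, one can find a string outside its range.*
3. *Some language in* NE *needs circuits of size $\Omega(2^n/n)$ at all large lengths, and for each $c$ some language in* NP *has no circuits of size $O(n^c)$.*
4. *If in addition $\mathrm{NP}\subseteq\mathrm{P/poly}$, then $\mathrm{PH}=\mathrm{DIFF}_m(\mathrm{NP})$.*

**Proof:** Part 1 follows from Theorem 3.3 and Proposition 2.2. Part 2 follows from Theorem 3.4 and part 1 of Theorem 2.4.

For part 3, Li [19], building on work of Chen, Hirahara, and Ren, proved that the $2^{O(n)}$-time analog of $\mathrm{S}_2^p$ contains a language that needs size $2^n/n$ at all large lengths. By padding and Theorem 3.3, this language is the symmetric difference of $m$ sets in NE. Their disjoint union, marked with prefixes of a fixed length, needs size $\Omega(2^n/n)$. The statement about NP follows in the same way from the fixed-polynomial lower bounds for $\mathrm{S}_2^p$ [6].

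Part 4 holds because $\mathrm{NP}\subseteq\mathrm{P/poly}$ implies $\mathrm{PH}=\mathrm{S}_2^p$, an observation of Sengupta (see [6]). ∎

The provability hypothesis in Theorem 3.4 cannot be removed by relativizing methods. Relative to the oracle of Theorem 4.1, finding a test slot of length $n_s$ that is off is a total $\Sigma_2^p$ search problem, and it is not in $\mathrm{FP}^{\mathrm{NP}}$.

We have not settled whether, without oracles, $\mathrm{P}^{\mathrm{NP}[1]}=\mathrm{P}^{\mathrm{NP}[2]}$ implies $\mathrm{NP}=\mathrm{coNP}$, or whether a collapse of BH implies $\mathrm{BH}=\mathrm{ZPP}^{\mathrm{NP}}$. By [3] and Theorem 4.1, a proof of either would have to be nonrelativizing.

## References

[1] R. Beigel, R. Chang, and M. Ogiwara. A relationship between difference hierarchies and relativized polynomial hierarchies. *Mathematical Systems Theory* 26, 1993.

[2] E. Böhler, C. Glaßer, and D. Meister. Error-bounded probabilistic computations between MA and AM. *Journal of Computer and System Sciences* 72, 2006.

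[3] H. Buhrman and L. Fortnow. Two queries. *Journal of Computer and System Sciences* 59, 1999.

[4] S. Buss. *Bounded Arithmetic*. Bibliopolis, 1986.

[5] S. Buss. Relating the bounded arithmetic and polynomial time hierarchies. *Annals of Pure and Applied Logic* 75, 1995.

[6] J.-Y. Cai. $\mathrm{S}_2^p\subseteq\mathrm{ZPP}^{\mathrm{NP}}$. *Journal of Computer and System Sciences* 73, 2007.

[7] J.-Y. Cai, T. Gundermann, J. Hartmanis, L. Hemachandra, V. Sewelson, K. Wagner, and G. Wechsung. The boolean hierarchy I: Structural properties. *SIAM Journal on Computing* 17, 1988.

[8] R. Canetti. More on BPP and the polynomial-time hierarchy. *Information Processing Letters* 57, 1996.

[9] R. Chang and J. Kadin. On computing boolean connectives of characteristic functions. *Mathematical Systems Theory* 28, 1995.

[10] R. Chang and J. Kadin. The boolean hierarchy and the polynomial hierarchy: A closer connection. *SIAM Journal on Computing* 25, 1996.

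[11] L. Fortnow, A. Pavan, and S. Sengupta. Proving SAT does not have small circuits with an application to the two queries problem. *Journal of Computer and System Sciences* 74, 2008.

[12] S. Cook and J. Krajíček. Consequences of the provability of $\mathrm{NP}\subseteq\mathrm{P/poly}$. *Journal of Symbolic Logic* 72, 2007.

[13] E. Hemaspaandra, L. Hemaspaandra, and H. Hempel. What's up with downward collapse: Using the easy-hard technique to link boolean and polynomial hierarchy collapses. arXiv:cs/9910002.

[14] E. Hemaspaandra, L. Hemaspaandra, and H. Hempel. Using the no-search easy-hard technique for downward collapse. arXiv:cs/0106037, 2001.

[15] E. Hirsch and I. Volkovich. The ultimate Karp–Lipton collapse. arXiv:2611.16096, 2026.

[16] E. Jeřábek. Approximate counting by hashing in bounded arithmetic. *Journal of Symbolic Logic* 74(3):829–860, 2009.

[17] J. Kadin. The polynomial time hierarchy collapses if the boolean hierarchy collapses. *SIAM Journal on Computing* 17, 1988. Erratum in volume 20, 1991.

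[18] J. Köbler, U. Schöning, and K. Wagner. The difference and truth-table hierarchies for NP. *RAIRO Theoretical Informatics and Applications* 21, 1987.

[19] Z. Li. Symmetric exponential time requires near-maximum circuit size: Simplified, truly uniform. *Proceedings of STOC*, 2024.

[20] M. A. Mahmoud. An oracle relative to which the Boolean hierarchy collapses to its second level and $\Sigma_2^p\ne\Pi_2^p$. arXiv:2612.31912, 2026.

[21] A. Maciel, T. Pitassi, and A. Woods. A new proof of the weak pigeonhole principle. *Journal of Computer and System Sciences* 64, 2002.

[22] J. Paris, A. Wilkie, and A. Woods. Provability of the pigeonhole principle and the existence of infinitely many primes. *Journal of Symbolic Logic* 53, 1988.

[23] A. Razborov. Bounded arithmetic and lower bounds in boolean complexity. In *Feasible Mathematics II*. Birkhäuser, 1995.

[24] A. Russell and R. Sundaram. Symmetric alternation captures BPP. *Computational Complexity* 7, 1998.

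[25] D. Zambella. Notes on polynomially bounded arithmetic. *Journal of Symbolic Logic* 61, 1996.
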